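\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lemma}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{cor}[thm]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{\sc Definition}
\newtheorem{remark}[thm]{\sc Remark}
\numberwithin{equation}{section}

\newcommand{\hl}[1]{\textbf{\textit{#1}}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\FG}{F_{\mathrm{GUE}}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Tr}{Tr}

\title{Cutoff for L\'evy Processes on $SU_q(N)$ and Its Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

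\begin{document}

\begin{abstract}
Fix $0<q<1$ and a rotation invariant generating functional $\psi$ on $SU_q(2)$ that does not live on the circle. Placing a copy of $\psi$ on each diagonal $2\times2$ block gives a L\'evy process on $SU_q(N)$. We prove that, as $N\to\infty$, every such process has a total variation cutoff at time $2N/v$, where $v=(1-q^2)\psi(\gamma^*\gamma)$. The error term is $O(N^{1/3}\log N)$, and the exponent $1/3$ is optimal. On the quantum Grassmannians we determine the whole cutoff profile. It is given by the GUE Tracy--Widom distribution, whatever the choice of $\psi$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a compact connected Lie group. Hunt's formula \cite{Hunt} lists the generators of all L\'evy processes on $G$. A basic question about the processes themselves is how long they take to approach the Haar measure. For Brownian motion on the classical groups of large rank, M\'eliot \cite{Me} proved that there is a \hl{cutoff}: the total variation distance falls from nearly $1$ to nearly $0$ within a period that is negligible compared with the waiting time.

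In Sch\"urmann's theory \cite{Sch}, a L\'evy process on a compact quantum group is given by a generating functional $\Psi$. Its law at time $t$ is the state $\mu_t=e_\star^{t\Psi}$, to be compared with the Haar state $h$. Cutoff in this setting has been established by Freslon \cite{Fr}, by Freslon, Teyssier, and Wang \cite{FTW}, and by Delhaye \cite{De1,De2}. These results concern free quantum groups of Kac type and rest on character theory for central states. To our knowledge, no cutoff theorem is known for $SU_q(N)$.

The generators on $SU_q(N)$ are known. Hunt's formula is due to Sch\"urmann and Skeide \cite{SS} for $N=2$, and to Franz, Kula, Lindsay, and Skeide \cite{FKLS} for all $N$. It shows that gaussian processes never leave the maximal torus, so there is no Brownian motion in the usual sense. Among the problems at the end of \cite{FKLS} are those of finding Laplace operators that reflect the structure of $SU_q(N)$, and of composing processes that live on quantum subgroups. Here we determine the mixing time of the processes composed from the simple root subgroups.

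Write $\left(\begin{smallmatrix}\alpha&-q\gamma^*\\ \gamma&\alpha^*\end{smallmatrix}\right)$ for the fundamental matrix of $SU_q(2)$. Let $\psi$ be a generating functional on $SU_q(2)$ that is \hl{rotation invariant}, that is, invariant under $\alpha\mapsto\alpha$, $\gamma\mapsto e^{i\vartheta}\gamma$. We assume that
$$
r:=\psi(\gamma^*\gamma)>0,\qquad\text{and put}\qquad v:=(1-q^2)r .
$$
(If $r=0$, then $\psi$ lives on the circle.) With $s_i$ the restriction from $SU_q(N)$ to the block $\{i,i+1\}$, the associated \hl{nearest neighbour L\'evy process} is given by
$$
\Psi:=\sum_{i=1}^{N-1}\psi\circ s_i,\qquad \mu_t:=e_\star^{t\Psi},\qquad d_N(t):=\tfrac12\|\mu_t-h\|_{C(SU_q(N))^*}.
$$
In Theorem \ref{main} we prove that there is a constant $C$ such that, for all $z\in\mathbb R$,
$$
\lim_{N\to\infty}d_N\Bigl(\frac{2N+CN^{1/3}\log N}{v}\Bigr)=0,
\qquad
\liminf_{N\to\infty}d_N\Bigl(\frac{2N+zN^{1/3}}{v}\Bigr)\ge1-\FG(z/2).
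$$
Here $\FG$ is the GUE Tracy--Widom distribution function. Thus there is cutoff at time $2N/v$, and this time depends on $\psi$ only through $r$.

Let $d_{N,k}(t)$ be the same distance after restriction to the quantum Grassmannian $SU_q(N)/S(U_q(k)\times U_q(N-k))$. In Theorem \ref{profile} we prove that, if $k/N\to\theta\in(0,1)$, then
\begin{equation}\label{ctheta}
d_{N,k}\Bigl(\frac{(\sqrt k+\sqrt{N-k})^2+zN^{1/3}}{v}\Bigr)\longrightarrow1-\FG(c_\theta z),
\quad
c_\theta:=\frac{(\theta(1-\theta))^{1/6}}{(\sqrt\theta+\sqrt{1-\theta})^{4/3}} .
\end{equation}

\begin{remark}
The functional $\psi$ may be unbounded, and may have a drift and a gaussian part. Rotation invariance holds for every $\psi$ that is GNS-symmetric in the sense of Cipriani, Franz, and Kula \cite{CFK}, because such a $\psi$ is invariant under the square of the antipode. The simplest example is $\psi=h_{SU_q(2)}-\e$, the nearest neighbour Kac walk, with cutoff time $2N(1+q^2)/(1-q^2)$. On the classical group $SU(N)$ the same walk needs a time of order at least $N^2$; see Remark \ref{kac}.
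\end{remark}

The proof starts from the observation that squared quantum minors evolve like the asymmetric simple exclusion process (ASEP). For ASEP on a segment, cutoff is due to Labb\'e and Lacoin \cite{LL} and the profile to Bufetov and Nejjar \cite{BN}, building on Tracy and Widom \cite{TW}. Zhang \cite{Zh} found the profile of the multi-species version. We use the results of \cite{BN} as an input, and they are the source of $\FG$. ASEP also appears as the mean dynamics of a different quantum model, that of Jin, Krajenbrink, and Bernard \cite{JKB}.

This observation gives the lower bounds. The difficulty is in the upper bounds. The minors span a finite-dimensional space, while the distances involve an infinite-dimensional noncommutative algebra, in which the monotone couplings of \cite{LL,BN,Zh} are not available. Nor need $\mu_t$ have a density. We show that the minors control an energy operator in Soibelman's representation, and we prove a logarithmic Sobolev inequality for states of low energy. Together these imply that, once all the exclusion processes have mixed, the quantum group follows within a time polynomial in $\log N$.

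\medskip
Section \ref{prelim} collects the background and an entropy lemma. Section \ref{gap} establishes a spectral gap that is uniform in $N$. Section \ref{grass} treats the Grassmannians, and Section \ref{cutoff} the quantum group. Section \ref{final} lists what remains open.

\medskip\noindent
{\bf Conventions and choices.}
The parameter $q\in(0,1)$ and the functional $\psi$ are fixed. The letters $c,C$ denote positive constants that may depend on $q$ and $\psi$, but not on $N$, $k$, $R$, or time. Their values may change from line to line. Intervals consist of integers. We write $[n]:=(q^{-n}-q^n)/(q^{-1}-q)$ and $k':=N-k$. Spectral projections are written like events, for instance $\{b\le R\}$.

\section{Preliminaries}\label{prelim}

\subsection{The quantum group $SU_q(N)$}

We use the conventions of \cite{FKLS} for $G=SU_q(N)$, its generators $u_{jk}$, comultiplication $\Delta$, counit $\e$, and convolution $\star$. In particular, $\gamma$ is normal, $\alpha\gamma=q\gamma\alpha$, and $\alpha^*\alpha+\gamma^*\gamma=1=\alpha\alpha^*+q^2\gamma^*\gamma$. For corepresentation theory see \cite{KS,NYM}. A \hl{generating functional} is a hermitian functional on the Hopf $*$-algebra that vanishes at $1$ and is nonnegative on $a^*a$ for all $a\in\ker\e$.

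The diagonal torus is $T$, with Haar state $h_T$. Every interval $K\subset[1,N]$ gives a subgroup $SU_q(|K|)$, the \hl{block} $K$, with Haar state $h_K$. We regard $h_T$ and $h_K$ as states on $C(G)$. A functional is \hl{$T$-central} if its matrix in every corepresentation preserves the weight spaces. The functionals $\psi_i:=\psi\circ s_i$, $h_K$, and $\mu_t$ are $T$-central.

For fixed $k$, the quantum minors $\xi_{IJ}$ with $k$-element row set $I$ and column set $J$ form a unitary corepresentation \cite{NYM}. The restriction of $\xi_{IJ}$ to a block vanishes unless $I$ and $J$ agree outside that block. If $I$ contains both or neither of $i,i+1$, then $s_i(\xi_{II})=1$. If $i\in I$, $i+1\notin I$, and $I'$ arises from $I$ by replacing $i$ with $i+1$, then
\begin{equation}\label{minors}
s_i\begin{pmatrix}\xi_{II}&\xi_{II'}\\ \xi_{I'I}&\xi_{I'I'}\end{pmatrix}
=\begin{pmatrix}\alpha&-q\gamma^*\\ \gamma&\alpha^*\end{pmatrix}.
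\end{equation}

\subsection{Soibelman's representations and the Haar state}

Let $\rho$ be the representation of $SU_q(2)$ on $\ell^2(\mathbb N_0)$ with $\rho(\alpha)|n\rangle=\sqrt{1-q^{2n}}\,|n-1\rangle$ and $\rho(\gamma)|n\rangle=q^n|n\rangle$. For a reduced word $w=\sigma_{i_1}\cdots\sigma_{i_l}$ in the adjacent transpositions, put
$$
\pi_w:=(\rho\circ s_{i_1})\star\dots\star(\rho\circ s_{i_l})\qquad\text{on}\qquad H_w:=\ell^2(\mathbb N_0)^{\otimes l}.
$$
By Soibelman \cite{So}, $\pi_w$ is irreducible, and its equivalence class depends only on the permutation $w$.

Label the $j$-th tensor factor by the root $\sigma_{i_1}\cdots\sigma_{i_{j-1}}(e_{i_j}-e_{i_j+1})$. The labels are the roots $e_a-e_b$ with $a<b$ and $w^{-1}(a)>w^{-1}(b)$. Such a root has \hl{height} $b-a$, and it \hl{covers} $m$ if $a\le m<b$. The basis vector $|n_1,\dots,n_l\rangle$ has $n_j$ \hl{quanta} carrying the $j$-th label. Its \hl{degree} is the sum of the labels of all its quanta. Let $b^w_m$ be the operator counting the quanta that cover $m$, so that the degree is $\sum_mb_m^w(e_m-e_{m+1})$. We define the \hl{energy} and the \hl{Gibbs state} by
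$$
\cE^w:=\sum_mb^w_m,\qquad \Gamma_w:=Z_w^{-1}\Tr(q^{2\cE^w}\,\cdot\,),\qquad Z_w:=\Tr q^{2\cE^w}.
$$

By induction on $l$, the operator $\pi_w(u_{jk})$ changes the degree by $e_{w(k)}-e_j$. By irreducibility this property determines the grading up to a shift, and the lowest degree is $0$. So the grading does not depend on the reduced word.

Let $w_0$ be the longest permutation, $\pi:=\pi_{w_0}$, $H:=H_{w_0}$, and $\beta_m:=b_m^{w_0}$. The formula of Reshetikhin and Yakimov \cite[Section 5]{RY} for the Haar state reads
\begin{equation}\label{haar}
h=(\Gamma_{w_0}\circ\pi)\star h_T .
\end{equation}
Note that $Z_{w_0}=\prod_{a<b}(1-q^{2(b-a)})^{-1}\le C^N$.

For an interval $K$, let $w_k^K$ be the permutation of $K$ that moves the first $k$ points to the end, preserving their order and the order of the others. Put $w_k:=w_k^{[1,N]}$. The labels of $w_k$ are exactly the roots that cover $k'$. At most $n$ of them have height $n$. Hence $Z_{w_k}$ and $\Gamma_{w_k}(q^{-\cE^{w_k}})$ are bounded uniformly in $k$ and $N$, and
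\begin{equation}\label{macmahon}
Z_{w_k}\le Z:=\prod_{n\ge1}(1-q^{2n})^{-n},\qquad \Gamma_{w_k}\{\cE^{w_k}>R\}\le Cq^R.
\end{equation}

\subsection{The algebra of double cosets}\label{double}

Let $\A\subset C(G)$ consist of the elements that are invariant under left and right translation by $T$. Let $\A_k\subset\A$ consist of those that are also right invariant under the blocks $[1,k]$ and $(k,N]$. Since $\mu_t$ is $T$-central, averaging over $T$ gives
\begin{equation}\label{restrict}
2d_{N,k}(t)=\|\mu_t-h\|_{\A_k^*},\qquad \|\mu_t\star h_T-h\|=\|\mu_t-h\|_{\A^*}.
\end{equation}

The state $h$ is faithful on $C(G)$ \cite{Na}. So $\pi$ is faithful on $\A$ by \eqref{haar}, and we identify $\A$ with $\pi(\A)$. The restriction of $\pi$ to $C(G/T)$ is irreducible \cite[Theorem 5.9]{SD}. Taking the part of degree zero, we see that the weak closure of $\A$ is the algebra $M$ of all degree preserving operators on $H$. On $M$, the state $h=\Gamma_{w_0}$ is a faithful normal \emph{trace}. The norms $\|\cdot\|_p$ refer to this trace.

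The maps
$$
E_K:=(\id\otimes h_K)\Delta,\qquad S_t:=(\id\otimes\mu_t)\Delta,\qquad \Phi_t:=(\mu_t\otimes\id)\Delta
$$
preserve $\A$ and $h$, and so they extend normally to $M$. The $E_K$ are conditional expectations, and $\Phi_t$ preserves each $\A_k$. Suppose that $w_0=w\tilde w$, where $\tilde w$ reverses each of the disjoint intervals $K_1,\dots,K_j$ and fixes all other points. Then $H=H_w\otimes H_{\tilde w}$, and \eqref{haar} applied to the blocks gives
\begin{equation}\label{slice}
E_{K_1}\cdots E_{K_j}(a)=(\id\otimes\Gamma_{\tilde w})(a)\otimes1\qquad(a\in M).
\end{equation}
In particular, $\A_k$ acts on the tensor factor $H_{w_k}$ of $H$. We abbreviate $b_{k,m}:=b_m^{w_k}$ and $\cE_k:=\cE^{w_k}$. These operators commute with $\A_k$, and $b_{k,k'}=\beta_{k'}$.

The space $L^2(M)$ is the orthogonal sum, over the irreducible corepresentations $V$, of the spaces $\overline{V_0}\otimes V_0$ of coefficients between vectors of weight zero. Each summand carries a multiple of the tensor product inner product, because the matrix in Woronowicz's orthogonality relations is the identity on $V_0$. The three maps above act on one leg, by the matrix of $h_K$ or $\mu_t$ on $V_0$ or by its transpose.

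\subsection{The asymmetric simple exclusion process}\label{asep}

In ASEP, particles jump one step to the right at rate $r$ and one step to the left at rate $q^2r$, provided the target site is free. Let $X_t$ be this process on the $k$-element subsets of $[1,N]$, started at $[1,k]$. For $0<m<N$ define the \hl{lag}
$$
\lambda_m(I):=|I\cap[1,m]|-\max(m-k',0)\ge0,
$$
and put $\lambda_m:=0$ for all other $m$. The lag describes a Young diagram of area $\sum_m\lambda_m(I)$, which is empty for $I^*:=(k',N]$. The process is reversible with respect to the probability $\varpi(I)\propto q^{2\,\mathrm{area}(I)}$. For a positive integer $R$ put
$$
\Omega_R:=\{I:\lambda_{k'-R}(I)=\lambda_{k'+R}(I)=0\}.
$$
The area is at most $R^2$ on $\Omega_R$, and it exceeds $R$ outside. The generating function of partitions therefore gives
\begin{equation}\label{stat}
\varpi(I^*)\ge c,\qquad \min_{\Omega_R}\varpi\ge cq^{2R^2},\qquad \varpi(\Omega_R)\ge1-Cq^R.
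\end{equation}

Let $J_t(x)$ be the number of particles to the right of $x$ in ASEP on $\Z$ started at $(-\infty,0]$. Put $t_{N,k}(z):=\bigl((\sqrt k+\sqrt{k'})^2+zN^{1/3}\bigr)/v$. We use four known results.

\begin{enumerate}
\item[(E1)] The spectral gap of $X_t$ is at least $r(1-q)^2$; see \cite{LL}.

\item[(E2)] Let $k/N\to\theta\in(0,1)$ and $t=t_{N,k}(z)$. The total variation distance to $\varpi$ at time $t$, maximized over the initial configurations, tends to $1-\FG(c_\theta z)$. Moreover, $\PP(J_t(N-2k-R)\ge k-R)\to\FG(c_\theta z)$ for $R=\lfloor N^{1/10}\rfloor$. See \cite[Theorem 1 and Corollary 1]{BN}.

\item[(E3)] For $\tau=vt>1$, $|x|\le\tau/2$, and $s\ge0$,
$$
\PP\Bigl(J_t(x)\le\frac{(\tau-x)^2}{4\tau}-s\tau^{1/3}\Bigr)\le Ce^{-cs}.
$$
See Aggarwal, Corwin, and Ghosal \cite[Section 3 and Appendix B]{ACG}.

\item[(E4)] On a finite interval, occupy the sites $\le x$. Apply operations $O_1,\dots,O_j$ in this order, each of which either runs ASEP on a subinterval for some time or brings a subinterval into equilibrium. Then count the particles at sites $\le y$. The law of the result is unchanged if $x$ and $y$ are exchanged and the order of the operations is reversed. This is the colour-position symmetry, which comes from the anti-involution $T_w\mapsto T_{w^{-1}}$ of the Hecke algebra; see \cite{BB,BN}.
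\end{enumerate}

We also use the monotonicity of the basic coupling of $X_t$ with ASEP on a larger interval. An inequality between the two height functions persists on $[0,N]$ if it holds there initially and holds at $0$ and $N$ at all times. The following lemma puts the arguments of \cite{BN} into the form we need.

\begin{lemma}\label{aseplem}\leavevmode
\begin{enumerate}
\item In the situation of {\upshape(E2)}, both $\PP(X_t\in\Omega_R)$ and $\PP(\lambda_{k'-R}(X_t)\le R)$ tend to $\FG(c_\theta z)$.
\item Let $A>0$ and $R=\lceil A\log N\rceil$. There is $C_A$ such that $\PP(X_t\notin\Omega_R)\le Cq^R$ for $vt=2N+C_AN^{1/3}\log N$, all large $N$, and all $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (E2) and \eqref{stat}, the first event has probability at least $\FG(c_\theta z)-o(1)$. It is contained in the second, which says that at least $k-R$ particles are to the right of $k'-R$. ASEP on $\Z$ started at $(-\infty,k]$ always has at least $k$ particles to the right of $0$. By monotonicity, it has at least as many particles as $X_t$ to the right of any site in $[0,N]$. So the second event has probability at most $\PP(J_t(N-2k-R)\ge k-R)$, and (E2) applies again.

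(2) By particle-hole symmetry it suffices to bound $\PP(\lambda_m(X_t)>0)$ for $m=k'-R\ge1$. Work on $[1-L,N+L]$ with $L$ large. Let $O_1$ bring $(k-L,N+L]$ into equilibrium, let $O_2$ do the same for $[1-L,k]$, and let $O_3$ run ASEP on the whole interval for time $t$.

Occupy the sites $\le k$. After $O_1$ and $O_2$ there are still at least $k$ particles at sites $\le k$. Hence there are at least $\min(x,k)$ at sites $\le x$, for $0\le x\le N$. At all later times there are at least $k$ particles at sites $\le N$. By monotonicity and (E4), $\PP(\lambda_m(X_t)>0)$ is at most the probability of finding a particle at a site $\le k$ after occupying the sites $\le m$ and applying $O_3,O_2,O_1$.

Suppose that $O_3$ leaves at least $m+R$ particles to the right of $k$. Then $[1-L,k]$ contains at least $k+R$ holes. By \eqref{stat}, $O_2$ empties $[1-L,k-L]$, except with probability $Cq^R$. Then all $L+m$ particles take part in $O_1$, which puts them to the right of $N-m-R=k$, except with probability $Cq^R$. Letting $L\to\infty$, we get
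$$
\PP(\lambda_m(X_t)>0)\le\PP(J_t(k-m)<m+R)+Cq^R.
$$
For $x=k-m$ and $\tau=vt$ we have $|x|\le\tau/2$ and $(\tau-x)^2/4\tau\ge m+(\tau-2N)/4$. Now (E3) gives the claim if $C_A$ is large.
\end{proof}

\subsection{A key lemma}

A \hl{density} is a positive $f\in M$ with $h(f)=1$. For invertible densities put $\Ent f:=h(f\log f)$ and $D(f\|g):=h(f\log f-f\log g)$. We use Pinsker's inequality $\|f-1\|_1^2\le2\Ent f$, the Powers--St{\o}rmer inequality $\|\sqrt f-\sqrt g\|_2^2\le\|f-g\|_1$, and the monotonicity
\begin{equation}\label{hell}
\|\sqrt{Ef}-\sqrt{Eg}\|_2\le\|\sqrt f-\sqrt g\|_2\qquad(f,g\ge0)
\end{equation}
under trace preserving conditional expectations $E$; see Petz \cite{Pe}.

The first part of the next lemma is a tracial version of an inequality of Miclo \cite{Mi}. The passage to a measure on pairs of spectral values is the device of Nussbaum and Szko{\l}a \cite{NS}.

\begin{lemma}\label{key}
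Let $f,g$ be densities with spectra in $[e^{-a},e^a]$.
\begin{enumerate}
\item For $\delta\ge0$ we have $\Ent f-\Ent S_\delta f\ge1-\|S_\delta\sqrt f\|_2^2$.
\item If $\Pi\in M$ is a projection with $\Pi f\Pi\le\Lambda g$, then for every $\Lambda'\ge e$,
$$
D(f\|g)\le C\log\Lambda'\;\|\sqrt f-\sqrt g\|_2^2+4a\bigl(h(f\Pi^\perp)+\Lambda/\Lambda'\bigr).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\phi(s,t):=s\log(s/t)-s+t$. Then $\phi(s,t)\ge(\sqrt s-\sqrt t)^2$ always, and $\phi(s,t)\le C\log\Lambda'\,(\sqrt s-\sqrt t)^2$ if $s\le\Lambda't$. Let $e_f$ denote the spectral measure of $f$.

(1) Put $f':=S_\delta f$. The marginals of the positive measure $h(S_\delta(e_f(ds))\,e_{f'}(dt))$ are the laws of $f$ and $f'$. Integrating the lower bound for $\phi$ against it gives
$$
\Ent f-\Ent f'\ge2-2h\bigl(S_\delta(\sqrt f)\sqrt{f'}\bigr)\ge2-2\|S_\delta\sqrt f\|_2\ge1-\|S_\delta\sqrt f\|_2^2.
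$$

(2) Left multiplication by $f$ and right multiplication by $g$ commute on $L^2(M)$. Let $\mathfrak m$ be their joint spectral measure in the vector $1$. Then $D(f\|g)=\int\phi\,d\mathfrak m$ and $\|\sqrt f-\sqrt g\|_2^2=\int(\sqrt s-\sqrt t)^2d\mathfrak m$. On $\{s>\Lambda't\}$ we have $\phi\le2as$. So it remains to bound $\tau:=\int_{s>\Lambda't}s\,d\mathfrak m$.

Let $x\in L^2(M)$ be the image of $1$ under the spectral projection of that set. Then $\tau=h(fx)=\|\sqrt f\,x\|_2^2$ and $\|x\sqrt g\|_2^2\le\tau/\Lambda'$. Hence
$$
\tau=h(\Pi^\perp fx)+h(x\Pi f)\le h(f\Pi^\perp)^{1/2}\tau^{1/2}+\|x\Pi\sqrt f\|_2 .
$$
Moreover, $\|x\Pi\sqrt f\|_2^2\le\Lambda\|x\sqrt g\|_2^2\le\tau\Lambda/\Lambda'$. Thus $\tau\le2h(f\Pi^\perp)+2\Lambda/\Lambda'$.
\end{proof}

\section{The spectral gap}\label{gap}

We first compare $\psi$ with the generator of the Kac walk. Then we compute the angle between two neighbouring blocks.

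\subsection{The generator on one block}

Put $y:=\gamma^*\gamma$. Its spectrum is $\{0\}\cup\{q^{2n}:n\ge0\}$, and the Haar state of $SU_q(2)$ gives mass $(1-q^2)q^{2n}$ to $q^{2n}$. The diagonal coefficient of weight zero in the corepresentation of spin $l\in\mathbb N_0$ is the little $q$-Legendre polynomial $P_l(y)$. It is real, has degree $l$, and satisfies $P_l(0)=1$ and $h(P_lP_j)=\delta_{lj}/[2l+1]$; see \cite[Chapter 4]{KS}. The first statement below is a special case of Hunt's formula \cite{SS}. We include its short proof.

\begin{lemma}\label{levy}
There are $\nu_n\ge0$, not all zero, such that
$$
\psi(p(y))=\sum_{n\ge0}\nu_n\bigl(p(q^{2n})-p(0)\bigr)
$$
for all polynomials $p$. There is $\kappa>0$ such that $\psi(P_l(y))\le-\kappa$ for all $l\ge1$.
\end{lemma}

\begin{proof}
Let $(\varrho,\eta,\psi)$ be the Sch\"urmann triple of $\psi$. Then $\psi(yp(y))=\langle\eta(\gamma),p(\varrho(y))\eta(\gamma)\rangle$ is the integral of $p$ against a positive measure of mass $r$ on the spectrum of $y$. Applying $\eta$ to $\alpha\gamma=q\gamma\alpha$ gives $(\varrho(\alpha)-q)\eta(\gamma)=q\varrho(\gamma)\eta(\alpha)$. The kernel of $\varrho(\gamma)$ is reducing, and $\varrho(\alpha)$ is unitary on it. So $\eta(\gamma)$ is orthogonal to this kernel, and the measure has no atom at $0$. We write its other masses as $q^{2n}\nu_n$.

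Fix $n$ with $\nu_n>0$. Since $\|P_l(y)\|\le1$, we have $\psi(P_l(y))\le-\nu_n(1-P_l(q^{2n}))$. The column of the unitary corepresentation that contains $P_l(y)$ also contains a nonzero multiple of $\gamma^l\alpha^{*l}$, and $\rho(\gamma^l\alpha^{*l})$ is injective. Hence $P_l(q^{2n})<1$ for $l\ge1$. Finally, $(1-q^2)q^{2n}P_l(q^{2n})^2\le1/[2l+1]$, so $P_l(q^{2n})\to0$ as $l\to\infty$.
\end{proof}

\subsection{Angles between blocks}

In a finite-dimensional unitary corepresentation $V$, we also write $E_K$ for the matrix of $h_K$. It is the orthogonal projection onto the vectors fixed by the block $K$. Put $E_i:=E_{\{i,i+1\}}$ and $Q_i:=1-E_i$. Then $E_K$ is the infimum of the $E_i$ with $i,i+1\in K$, and $E_i$ commutes with $E_j$ if $|i-j|\ge2$. Put
$$
\chi:=\frac1{q+q^{-1}}<\frac12 .
$$

\begin{lemma}\label{angle}
We have $\|E_iE_{i+1}-E_i\wedge E_{i+1}\|\le\chi$.
\end{lemma}

\begin{proof}
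We may assume that $N=3$ and that $V$ is irreducible and nontrivial, so that $E_1\wedge E_2=0$. Both projections preserve weights, and only the weight $0$ is orthogonal to both simple roots. So we may restrict to $V_0$. By the branching rule, $E_1V_0=0$ unless $V$ has highest weight $(n,0,-n)$, and in that case $E_1V_0$ is a line. Let $\varphi_n$ be the diagonal coefficient of a unit vector in this line. Then $\|E_2E_1\|^2=h_{\{2,3\}}(\varphi_n)$.

We identify the spherical function $\varphi_n$; compare \cite{NYM}. The element $\tilde y:=1-u_{33}u_{33}^*$ is invariant on both sides under $T$ and the block $\{1,2\}$. Its powers up to order $n$ are coefficients of $(u\otimes\bar u)^{\otimes n}$, so they lie in the span of $\varphi_0,\dots,\varphi_n$. Counting dimensions, we see that $\varphi_n$ is a polynomial of degree $n$ in $\tilde y$. Applying $\e$ shows that its value at $0$ is $1$.

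We have $s_2(\tilde y)=y$ and $\pi_{\sigma_1\sigma_2\sigma_1}(\tilde y)=1\otimes\rho(y)\otimes1$, where the middle label has height $2$. By \eqref{haar}, the law of $\tilde y$ under $h$ has a density proportional to $y$ with respect to the law of $y$. The $\varphi_n$ are orthogonal for this law, so they are the normalized kernel polynomials at $0$. Since $\sum_{l\le n}[2l+1]=[n+1]^2$, this means
$$
\varphi_n=\frac1{[n+1]^2}\sum_{l=0}^n[2l+1]P_l(\tilde y).
$$
Therefore $h_{\{2,3\}}(\varphi_n)=[n+1]^{-2}\le\chi^2$ for $n\ge1$.
\end{proof}

Deriving a gap from angles is a familiar method in the theory of property (T); see Kassabov \cite{Ka}. In our case it also gives a decay estimate.

\begin{prop}\label{gapprop}\leavevmode
\begin{enumerate}
\item For every interval $K$,
$$
\sum_{i,i+1\in K}Q_i\ge\Bigl(1-2\chi\cos\frac{\pi}{|K|}\Bigr)(1-E_K)\ge(1-2\chi)(1-E_K).
$$
\item For $1\le k\le n-2$ and $n\le N$, we have $\|E_{(k,n]}E_{[1,n-1]}-E_{[1,n]}\|\le Cq^{n-k}$.
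\end{enumerate}
\end{prop}

\begin{proof}
The quantity in Lemma \ref{angle} is unchanged when both projections are replaced by their complements. Let $\zeta$ be a vector and put $a_i:=\|Q_i\zeta\|$. Splitting off $(Q_i\wedge Q_{i+1})\zeta$, we obtain
\begin{equation}\label{cross}
\operatorname{Re}\langle Q_i\zeta,Q_{i+1}\zeta\rangle\ge-\chi a_ia_{i+1},\qquad\langle Q_i\zeta,Q_j\zeta\rangle\ge0\quad(|i-j|\ge2).
\end{equation}

(1) Let $Q$ be the sum. By \eqref{cross} and the spectrum of the path graph,
$$
\|Q\zeta\|^2\ge\sum a_i^2-2\chi\sum a_ia_{i+1}\ge\Bigl(1-2\chi\cos\frac\pi{|K|}\Bigr)\langle\zeta,Q\zeta\rangle.
$$
The kernel of $Q$ is the range of $E_K$, and the claim follows.

(2) Let $\zeta$ be a unit vector fixed by $E_{[1,n-1]}$. Put $\zeta_t:=\exp(-t\sum_{k<j<n}Q_j)\zeta$ and $a_i(t):=\|Q_i\zeta_t\|$ for $k\le i<n$. These functions are Lipschitz. With $a_n:=0$, \eqref{cross} gives almost everywhere
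$$
a_k'\le\chi a_{k+1},\qquad a_i'\le-a_i+\chi\bigl(1_{i>k+1}\,a_{i-1}+a_{i+1}\bigr)\quad(k<i<n).
$$
Since $\chi(q+q^{-1})=1$, the sum $\sum_{k\le i<n}q^{i-k}a_i(t)$ is nonincreasing. At $t=0$ only $a_{n-1}$ can be nonzero. Hence the limit $\zeta_\infty=E_{(k,n]}\zeta$ satisfies $\|Q_k\zeta_\infty\|\le q^{n-1-k}$. Moreover, $Q_i\zeta_\infty=0$ for all other $i<n$. Part (1) for $K=[1,n]$ now gives $\|\zeta_\infty-E_{[1,n]}\zeta\|\le(1-2\chi)^{-1/2}q^{n-1-k}$.
\end{proof}

By Subsection \ref{double}, these estimates hold on $L^2(M)$ as well. For $\zeta\in L^2(M)$ put $\cQ(\zeta):=\sum_i\|Q_i\zeta\|_2^2$.

\begin{cor}\label{gapcor}
The operators $S_t$ and $\Phi_t$ are self-adjoint on $L^2(M)$, and have norm at most $e^{-\kappa(1-2\chi)t}$ on the orthogonal complement of $1$. Moreover,
$$
\|\zeta\|_2^2-\|S_t\zeta\|_2^2\ge2\kappa\int_0^t\cQ(S_u\zeta)\,du .
$$
\end{cor}

\begin{proof}
On the part of $V_0$ that has spin $l$ for the block $\{i,i+1\}$, the matrix of $\psi_i$ is the real scalar $\psi(P_l(y))$. By Lemma \ref{levy}, the matrix of $\Psi$ on $V_0$ is therefore self-adjoint and at most $-\kappa\sum_iQ_i$. Apply Proposition \ref{gapprop}(1).
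\end{proof}

\section{The case of quantum Grassmannians}\label{grass}

In this section we fix $0<k<N$ and put $\xi_I:=\xi_{I,[1,k]}$ and $x_I:=\xi_I^*\xi_I$. The $x_I$ are positive elements of $\A_k$ with sum $1$.

\subsection{Minors, exclusion, and energy}

\begin{lemma}\label{intertwine}
For every state $\omega$ on $\A_k$, the numbers $\omega(\Phi_tx_I)$ form the law at time $t$ of ASEP with initial law $(\omega(x_I))_I$. In particular, $\mu_t(x_I)=\PP(X_t=I)$ and $h(x_I)=\varpi(I)$.
\end{lemma}

\begin{proof}
We have $(\psi_i\otimes\id)\Delta(x_I)=\sum_{J,J'}\psi_i(\xi_{IJ}^*\xi_{IJ'})\,\xi_J^*\xi_{J'}$. This is $0$ if $I$ contains both or neither of $i,i+1$. For $I,I'$ as in \eqref{minors}, rotation invariance removes the terms with $J\ne J'$. Since $\psi(\alpha^*\alpha)=-r$ and $\psi(\alpha\alpha^*)=-q^2r$, we get
$$
(\psi_i\otimes\id)\Delta(x_{I'})=rx_I-q^2rx_{I'}=-(\psi_i\otimes\id)\Delta(x_I).
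$$
Summing over $i$ gives the forward equation of ASEP. For the last assertion take $\omega=\e$ and $\omega=h$.
\end{proof}

\begin{remark}\label{kac}
For the Kac walk, $r=1/(1+q^2)$, and a single particle has spectral gap $1-2\chi\cos(\pi/N)$. So Proposition \ref{gapprop}(1) is sharp, and the spectral gap of the nearest neighbour Kac walk on $SU_q(N)$ is exactly
$$
1-\frac{2\cos(\pi/N)}{q+q^{-1}}.
$$
Lemma \ref{intertwine} also holds for $q=1$. There it shows that the gap is $O(N^{-2})$.
\end{remark}

The next lemma relates the exclusion process to the grading of $H_{w_k}$.

\begin{lemma}\label{energy}
For all $m$ and $I$,
$$
x_I\,\{b_{k,m}<\lambda_m(I)\}=0,\qquad\sum_{J:\ \lambda_m(J)=0}x_J=q^{2b_{k,m}}.
$$
\end{lemma}

\begin{proof}
The operator $\pi_{w_k}(\xi_I)$ lowers the degree by
$$
\sum_{i\in I}e_i-\sum_{i\in I^*}e_i=\sum_m\lambda_m(I)(e_m-e_{m+1}).
$$
This gives the first identity. For the second we may assume $0<m<N$. We factor $w_k=w'w''$, with lengths adding, as
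\begin{equation}\label{factor}
w_k=w_k^{(m,N]}\cdot w_k^{[1,m+k]}\quad(m\le k'),\qquad
w_k=w_{m-k'}^{[1,m]}\cdot w_{N-m}^{(m-k',N]}\quad(m\ge k').
\end{equation}
In both cases, the labels of $w'$ are exactly those labels of $w_k$ that do not cover $m$. So $b_{k,m}$ is the number of quanta in the factor $H_{w''}$. Now
$$
\pi_{w_k}(\xi_I)=\sum_J\pi_{w'}(\xi_{IJ})\otimes\pi_{w''}(\xi_J).
$$
In a nonzero term we have $\lambda_m(I)=\lambda_m(J)$, and $J$ agrees with $[1,k]$ outside the block of $w''$. The only such $J$ with $\lambda_m(J)=0$ is $J_0:=w''[1,k]$. By unitarity, the sum in the statement is therefore $1\otimes\pi_{w''}(\xi_{J_0}^*\xi_{J_0})$.

The number of unit steps needed to move $[1,k]$ to $J_0$ equals the length of $w''$. So only one term contributes to $\pi_{w''}(\xi_{J_0})$, namely the one in which every letter moves a particle to the right. By \eqref{minors}, this term is $\rho(\gamma)\otimes\dots\otimes\rho(\gamma)$.
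\end{proof}

Consequently, the projections $\{b_{k,m}\le R\}$ and $\{\cE_k\le R\}$ lie in the centre of the $C^*$-algebra $\A_k$. We may evaluate arbitrary states on them and on their complements, whether or not the states are normal.

\subsection{Mixing from low energy}

Consider the central projection
$$
B_R:=\{b_{k,k'-R}=b_{k,k'+R}=0\}\in\A_k .
$$
By Lemma \ref{energy},
\begin{equation}\label{box}
1-B_R\le\frac{2}{1-q^2}\sum_{I\notin\Omega_R}x_I .
\end{equation}
The energy is unbounded on $B_R$, so the spectral gap alone says nothing about states supported there. We combine it with a Doeblin argument.

\begin{prop}\label{doeblin}
For $R\ge C$, $s\ge CR^3$, and every state $\omega$ on $\A_k$,
$$
\tfrac12\|\omega\circ\Phi_s-h\|_{\A_k^*}\le\omega(1-B_R)+Cq^R .
$$
\end{prop}

\begin{proof}
Write $B:=B_R$ and $\omega_s:=\omega\circ\Phi_s$. As $B$ is central, we may assume that $\omega(B)=1$. By Lemma \ref{energy}, the law $(\omega(x_I))_I$ is then carried by $\Omega_R$. By (E1) and \eqref{stat}, there is $s_1=O(R^2)$ such that $(\omega_s(x_I))_I$ is within $q^R$ of $\varpi$ in total variation for all $s\ge s_1$. For these $s$, by \eqref{box} and Lemma \ref{energy},
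\begin{equation}\label{stay}
\omega_s(1-B)\le Cq^R,\qquad\omega_s(q^{2b_{k,k'}})=\omega_s(x_{I^*})\ge c .
\end{equation}

On $B$ we have $\cE_k\le2Rb_{k,k'}$. So there are constants $c_1,C_1>0$ with $\omega_{s_1}\{\cE_k\le C_1R\}\ge c_1$. This central projection has finite rank on $H_{w_k}$. By \eqref{macmahon}, each of its nonzero subprojections in $\A_k$ has trace at least $q^{2C_1R}/Z$. Hence $\omega_{s_1}=c_1\omega'+(1-c_1)\omega''$ with states $\omega',\omega''$, where $\omega'$ has a density bounded by $Zq^{-2C_1R}$. By Corollary \ref{gapcor}, a further time $O(R)$ brings $\omega'$ within $\frac12$ of $h$ in norm.

Thus, for some $s_2=O(R^2)$, any two states supported by $B$ are at distance at most $2-c_1$ after time $s_2$. By the Jordan decomposition, $\Phi_{s_2}$ contracts hermitian functionals of mass zero supported by $B$ by the factor $1-c_1/2$.

Let $\delta$ be any hermitian functional with $\delta(1)=0$, and put $a:=\|\delta((1-B)\,\cdot\,)\|$. Then $\delta':=\delta(B\,\cdot\,)-\delta(B)\omega$ has mass zero and is supported by $B$. It satisfies $\|\delta'\|\le\|\delta\|$ and $\|\delta-\delta'\|\le2a$. Therefore
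$$
\|\delta\circ\Phi_{s_2}\|\le(1-c_1/2)\|\delta\|+2a .
$$
Apply this to $\delta=\omega_{s_1+js_2}-h$ for $j=0,1,\dots$. Each time $a\le Cq^R$, by \eqref{stay} and \eqref{macmahon}. After $O(R)$ steps the norm is at most $Cq^R$, and it does not increase afterwards.
\end{proof}

\begin{cor}\label{allk}
Let $A>0$ and $R=\lceil A\log N\rceil$. There is $C_A$ such that $\mu_t\{\cE_k>R\}\le Cq^R$ for all large $N$, all $k$, and all $t$ with $vt\ge2N+C_AN^{1/3}\log N$.
\end{cor}

\begin{proof}
At the time given by Lemma \ref{aseplem}(2), we have $\mu_t(1-B_R)\le Cq^R$ by \eqref{box}. By Proposition \ref{doeblin}, $d_{N,k}\le Cq^R$ from a time $CR^3$ later onwards. Now use \eqref{macmahon}.
\end{proof}

\subsection{The cutoff profile}

\begin{thm}\label{profile}
If $k/N\to\theta\in(0,1)$, then for every $z\in\mathbb R$,
$$
\lim_{N\to\infty}d_{N,k}\bigl(t_{N,k}(z)\bigr)=1-\FG(c_\theta z),
$$
with $c_\theta$ as in \eqref{ctheta}.
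\end{thm}

\begin{proof}
Put $t:=t_{N,k}(z)$, $F:=\FG(c_\theta z)$, $R:=\lfloor N^{1/10}\rfloor$, and $Y:=\sum_{I\in\Omega_R}x_I$. Then $0\le Y\le1$. By Lemmas \ref{intertwine} and \ref{aseplem}(1), we have $\mu_t(Y)\to F$, while $h(Y)\to1$. This proves the lower bound.

Let $b:=\max(b_{k,k'-R},b_{k,k'+R})$, so that $B_R=\{b=0\}$. Lemma \ref{energy} and centrality give
$$
Y\le q^{2b}\le(1-q^2)B_R+q^2\{b\le R\}+q^{2R},\qquad\{b\le R\}\le\sum_{I:\ \lambda_{k'-R}(I)\le R}x_I .
$$
Applying $\mu_t$ and using both limits in Lemma \ref{aseplem}(1), we get
$$
F\le(1-q^2)\mu_t(B_R)+q^2F+o(1).
$$
Hence $\mu_t(B_R)\ge F-o(1)$, and Proposition \ref{doeblin} yields $d_{N,k}(t+CR^3)\le1-F+o(1)$. Since $R^3=o(N^{1/3})$, $d_{N,k}$ is nonincreasing, and $\FG$ is continuous, the upper bound follows.
\end{proof}

\section{Cutoff on $SU_q(N)$}\label{cutoff}

A state may be close to $h$ on every Grassmannian and still be far from $h$ on $G$. After Corollary \ref{allk}, the entropy may still be of order $N\log N$, and the spectral gap would need a time of that order to remove it. We need a faster mechanism.

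Throughout this section $N$ is large and $R:=\lceil A\log N\rceil$, with $A$ fixed so that $q^R\le N^{-22}$.

\begin{defi}
A density $f\in M$ has \hl{low energy} if $e^{-N^2}\le f\le e^{N^2}$ and $h(f\{\cE_k>R\})\le N^{-20}$ for all $k$.
\end{defi}

\subsection{Fibres of partial flag manifolds}

The conditional expectations $E_K$ have infinite index. On densities of low energy, however, they behave like expectations of small index. Put $\Lambda:=Z^2q^{-8R^2}$.

\begin{lemma}\label{fibre}
Let $f$ have low energy, let $1\le k<n\le N$, and put $g:=E_{[1,k]}E_{(k,n]}f$. There is a projection $\Pi\in M$ such that
$$
h(g\Pi^\perp)\le CN^{-20},\qquad\Pi g\Pi\le\Lambda E_{[1,n]}f .
$$
\end{lemma}

\begin{proof}
Factor $w_0=\bar w\,w\,\tilde w$. Here $\tilde w$ reverses $[1,k]$ and $(k,n]$, $w:=w_k^{[1,n]}$, and $\bar w$ is $w_n$ times the reversal of $(n,N]$. Then $H=H_{\bar w}\otimes H_w\otimes H_{\tilde w}$. Let $\Pi$ be the projection $\{\cE^w\le2R^2\}$ on the middle factor.

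By \eqref{slice}, $g$ acts on $H_{\bar w}\otimes H_w$, and $E_{[1,n]}f=\sum_jp_jg_{jj}$. In this sum $j$ runs through the basis of $H_w$, the $p_j$ are the weights of $\Gamma_w$, and the $g_{jj}$ are the diagonal entries of $g$, acting on $H_{\bar w}$. For $j$ in the range of $\Pi$ we have $p_j\ge\Lambda^{-1/2}$ by \eqref{macmahon}. So there are at most $\Lambda^{1/2}$ such $j$, and for them $\sum_jp_j^{-1}\le\Lambda$. For a vector $\zeta=\sum_j\zeta_j\otimes|j\rangle$ in the range of $\Pi$, the Cauchy--Schwarz inequality gives
$$
\langle\zeta,g\zeta\rangle\le\Lambda\sum_jp_j\langle\zeta_j,g_{jj}\zeta_j\rangle\le\Lambda\langle\zeta,(E_{[1,n]}f)\zeta\rangle .
$$
This is the second assertion.

Put $n':=N-n$. The permutation $\bar w$ shifts $[1,n]$ by $n'$. So, in the labelling of $H$, the operator $b_m':=b^w_{m-n'}$ counts those quanta of the middle factor that cover $m$. We claim that
\begin{equation}\label{compare}
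q^{2b_{k,m}}\le q^{2b_m'} .
\end{equation}
This is trivial unless $n'<m<N$. In that case, the second factorization in \eqref{factor}, applied to $w_n$, writes $\bar w$ as a permutation of $[1,m]$ times a permutation of $(m-n',N]$, with lengths adding. Hence $\pi_{\bar w}(\xi_{IJ})\ne0$ implies $|I\cap(m,N]|\le|J\cap(m-n',N]|$. For $J\subset[1,n]$ this says that $\lambda_{m-n'}(J)\le\lambda_m(I)$, where the lag of $J$ is computed in $[1,n]$. Now
$$
\pi(\xi_I)=\sum_{J\subset[1,n]}\pi_{\bar w}(\xi_{IJ})\otimes\pi_w(\xi_J)\otimes1 .
$$
So the column formed by the $\pi(\xi_I)$ with $\lambda_m(I)=0$ is obtained by applying a submatrix of a unitary to the column formed by the $1\otimes\pi_w(\xi_J)\otimes1$ with $\lambda_{m-n'}(J)=0$. Lemma \ref{energy}, for $N$ and for $n$, gives \eqref{compare}.

A quantum that covers both $k'$ and $m=k'\pm R$ has height greater than $R$. For these two values of $m$, \eqref{compare} therefore implies
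$$
(1-q^2)\{b_m'>0\}\le1-q^{2b_{k,m}}\le\{\cE_k>R\}.
$$
Also $\{b'_{k'}>R\}\le\{\beta_{k'}>R\}\le\{\cE_k>R\}$. All quanta of the middle factor cover $k'$. So, outside these three events, there are at most $R$ of them and each has height less than $2R$. Thus $\Pi^\perp\le C\{\cE_k>R\}$. Finally, $h(g\Pi^\perp)=h(f\Pi^\perp)$ by \eqref{slice}.
\end{proof}

\subsection{A logarithmic Sobolev inequality}

We decompose the entropy along the chain $SU_q(2)\subset\dots\subset SU_q(N)$, in the spirit of the martingale method of Lu and Yau \cite{LY}.

\begin{prop}\label{lsi}
Every density $f$ of low energy satisfies
$$
\Ent f\le CR^4\,\cQ(\sqrt f)+N^{-1}.
$$
\end{prop}

\begin{proof}
Put $f_n:=E_{[1,n]}f$. Then $f_1=f$, $f_N=1$, and $\Ent f=\sum_{n=2}^ND(f_{n-1}\|f_n)$. Use Lemma \ref{fibre} with $k=n-1$, and then Lemma \ref{key}(2) with $\Lambda'=\Lambda N^{20}$. This gives
\begin{equation}\label{step1}
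D(f_{n-1}\|f_n)\le CR^2\|\sqrt{f_{n-1}}-\sqrt{f_n}\|_2^2+CN^{-18}.
\end{equation}

Choose $L=O(R^2)$ with $\Lambda^{1/2}q^L\le N^{-10}$, and put $K:=(n-L,n]\cap[1,n]$. We claim that
\begin{equation}\label{step2}
\|E_{[1,n-1]}E_Kf-f_n\|_1\le CN^{-10}.
\end{equation}
For $n\le L$ the left-hand side is $0$. Otherwise take $g$ and $\Pi$ from Lemma \ref{fibre} with $k=n-L$, and put $\Theta:=E_KE_{[1,n-1]}-E_{[1,n]}$. Let $a\in M$ be a contraction. Since $\Theta a$ is fixed by $E_{[1,k]}$ and $E_K$,
$$
h\bigl((E_{[1,n-1]}E_Kf-f_n)a\bigr)=h(f\,\Theta a)=h(g\Pi^\perp\Theta a)+h(g\Pi\,\Theta a).
$$
The first term has modulus at most $2h(g\Pi^\perp)^{1/2}\le CN^{-10}$. For the second, note that $\Theta$ commutes with left multiplication by $\sqrt{f_n}$. So Proposition \ref{gapprop}(2) gives
$$
|h(g\Pi\,\Theta a)|\le\|\sqrt g\,\Pi\,\Theta a\|_2\le\Lambda^{1/2}\|\Theta(\sqrt{f_n}\,a)\|_2\le C\Lambda^{1/2}q^L .
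$$
This proves \eqref{step2}.

By \eqref{hell}, \eqref{step2}, and the Powers--St{\o}rmer inequality,
$$
\|\sqrt{f_{n-1}}-\sqrt{f_n}\|_2\le\|\sqrt f-\sqrt{E_Kf}\|_2+CN^{-5}.
$$
Applying \eqref{hell} to $f$ and $(E_K\sqrt f)^2$ shows that $\|\sqrt f-\sqrt{E_Kf}\|_2\le2\|\sqrt f-E_K\sqrt f\|_2$. By Proposition \ref{gapprop}(1),
$$
\|\sqrt{f_{n-1}}-\sqrt{f_n}\|_2^2\le C\sum_{i,i+1\in K}\|Q_i\sqrt f\|_2^2+CN^{-10}.
$$
Insert this into \eqref{step1} and sum over $n$. Each $i$ occurs at most $L$ times.
\end{proof}

\begin{cor}\label{flag}
If $vt\ge2N+CN^{1/3}\log N$, then $\|\mu_t-h\|_{\A^*}\le CN^{-1/2}$.
\end{cor}

\begin{proof}
Let $t_0$ be the time from Corollary \ref{allk}, so that $\mu_t\{\cE_k>R\}\le CN^{-22}$ for all $k$ and all $t\ge t_0$. The projection $\Pi_0:=\{\beta_m\le R\text{ for all }m\}$ has finite rank and lies in the centre of $\A$. Since $\beta_{k'}\le\cE_k$, we have $\mu_{t_0}(1-\Pi_0)\le CN^{-21}$.

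The energy on $\Pi_0$ is at most $NR$. So, on $\A$, the functional $\mu_{t_0}(\Pi_0\,\cdot\,)$ is given by a positive element of $\A\Pi_0$ of norm at most $C^Nq^{-2NR}$. Multiply this element by $1-N^{-21}$, and add the constant that makes its trace $1$. We obtain a density $f\in\A$ with $e^{-N^2}\le f\le e^{N^2}$ and $\|h(f\,\cdot\,)-\mu_{t_0}\|_{\A^*}\le CN^{-21}$.

The densities $S_sf$ obey the same two-sided bound. As $S_s$ is self-adjoint,
$$
\|h((S_sf)\,\cdot\,)-\mu_{t_0+s}\|_{\A^*}\le CN^{-21}.
$$
Hence $S_sf$ has low energy for every $s\ge0$. The function $U(s):=\Ent S_sf$ is continuous. By Lemma \ref{key}(1), Corollary \ref{gapcor}, and Proposition \ref{lsi}, its upper right derivative is at most
$$
-2\kappa\,\cQ(\sqrt{S_sf})\le-cR^{-4}\bigl(U(s)-N^{-1}\bigr).
$$
Since $U(0)\le N^2$, we get $U(s)\le2/N$ for $s\ge R^6$. Pinsker's inequality completes the proof.
\end{proof}

\subsection{Mixing along the torus}

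It remains to pass from $\A$ to $C(G)$. The jumps of $\psi$ suffice for this; no gaussian part is needed.

\begin{prop}\label{torus}
For all $t\ge0$, we have $\|\mu_t-\mu_t\star h_T\|\le CNe^{-ct}$.
\end{prop}

\begin{proof}
Let $T_i$ be the circle in the block $\{i,i+1\}$. As $h_T$ is the convolution of the states $h_{T_i}$, it suffices to show that $\|\mu_t-\mu_t\star h_{T_i}\|\le Ce^{-ct}$. Put $\delta:=t/n$, $\varphi:=e_\star^{\delta\psi}$, and $\varphi':=e_\star^{\delta(\Psi-\psi_i)}$. By the Lie product formula, $\mu^{(n)}:=((\varphi\circ s_i)\star\varphi')^{\star n}$ converges weak$^*$ to $\mu_t$. So we may estimate $\mu^{(n)}$ and let $n\to\infty$.

Let $\B_m\subset C(SU_q(2))$ be the closure of $\alpha^mC^*(1,y)$ for $m\ge0$, and put $\B_{-m}:=\B_m^*$. These spaces grade the algebra of rotation invariant elements. Let $E$ be the conditional expectation onto that algebra, so that $\varphi=\varphi\circ E$. Let $\mathcal D$ be the $C^*$-algebra spanned by the spaces $\B_m^{\otimes n}$, $m\in\Z$, with its contractive Fourier projections $F_m$. Consider the unital completely positive map
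$$
\Xi:=\bigl((E\circ s_i)\star\varphi'\bigr)^{\star n}\colon C(G)\longrightarrow C(SU_q(2))^{\otimes n}.
$$
Both $E\circ s_i$ and $\varphi'$ annihilate coefficients between vectors of different $T_i$-weights. Hence $\Xi$ takes values in $\mathcal D$, and
$$
\mu^{(n)}-\mu^{(n)}\star h_{T_i}=\varphi^{\otimes n}\circ(\id-F_0)\circ\Xi .
$$
It therefore suffices to bound $\varphi^{\otimes n}(x)$ for contractions $x\in\mathcal D$ with $F_0x=0$.

Call $\{y=q^{2j}\}$ the \hl{level} $j$. Let $p_j$ be its mass under $\varphi$, and put $p_j:=0$ for $j<0$. Fix $j_0$ with $\nu_{j_0}>0$. As $\delta\to0$, the positive measures $\delta^{-1}\varphi(y\,\cdot\,)$ on the spectrum of $y$ converge in moments, hence weakly. By Lemma \ref{levy}, $p_{j_0}/\delta\to\nu_{j_0}$.

Let $\Pi\in\mathcal D$ be the event that some factor has level at most $j_0$. Then $\varphi^{\otimes n}(\Pi^\perp)\le(1-p_{j_0})^n$. An element of $\B_m^{\otimes n}$ lowers the level of every factor by $m$. So $\Pi\,\B_m^{\otimes n}\,\Pi=0$ for $|m|>j_0$, and
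\begin{equation}\label{modes}
|\varphi^{\otimes n}(x)|\le2(1-p_{j_0})^{n/2}+\sum_{0<|m|\le j_0}\bigl|\varphi^{\otimes n}(\Pi\,F_m(x)\,\Pi)\bigr| .
\end{equation}

Let $m>0$, and let $W$ be the polar part of $\alpha$. Every element of the closure of $\B_m^{\otimes n}$ has the form $(W^m)^{\otimes n}g$, where $g$ is a continuous function of the $n$ copies of $y$ with the same norm. So the norm of $\varphi^{\otimes n}$ on this space is at most $\tau_m^n$, where $\tau_m$ is the total variation of the complex measure $g\mapsto\varphi(W^mg(y))$. By the Cauchy--Schwarz inequality, this measure has mass of modulus at most $\sqrt{p_jp_{j-m}}$ at level $j$, and at most $1-\sum_jp_j$ at $y=0$. Hence
$$
\tau_m\le1-\frac12\sum_{j\in\Z}(\sqrt{p_j}-\sqrt{p_{j-m}})^2\le1-\frac{p_{j_0}}{2(j_0+1)} .
$$
In the last step we wrote $\sqrt{p_{j_0}}$ as a telescoping sum of at most $j_0+1$ differences. Taking adjoints handles $m<0$. Since $np_{j_0}\to\nu_{j_0}t$, the right-hand side of \eqref{modes} is at most $Ce^{-ct}$ in the limit $n\to\infty$.
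\end{proof}

\subsection{The main result}

\begin{thm}\label{main}
Let $0<q<1$, and let $\psi$ be a rotation invariant generating functional on $SU_q(2)$ with $v=(1-q^2)\psi(\gamma^*\gamma)>0$. There is a constant $C$ such that the nearest neighbour L\'evy process on $SU_q(N)$ satisfies
$$
d_N\Bigl(\frac{2N+CN^{1/3}\log N}{v}\Bigr)\le\frac{C}{\sqrt N}
$$
for all large $N$. For every $z\in\mathbb R$,
$$
\liminf_{N\to\infty}d_N\Bigl(\frac{2N+zN^{1/3}}{v}\Bigr)\ge1-\FG(z/2).
$$
In particular, the process has a total variation cutoff at time $2N/v$.
\end{thm}

\begin{proof}
The upper bound follows from \eqref{restrict}, Corollary \ref{flag}, and Proposition \ref{torus}. For the lower bound, use $d_N\ge d_{N,k}$ and Theorem \ref{profile} with $k=\lfloor N/2\rfloor$. Here $(\sqrt k+\sqrt{k'})^2=2N+o(1)$ and $c_{1/2}=1/2$.
\end{proof}

Let $t_N(\epsilon):=\inf\{t:d_N(t)\le\epsilon\}$ be the mixing time. The two bounds together determine the exponent of its second order term.

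\begin{cor}
For every $\epsilon\in(0,1)$ we have $t_N(\epsilon)=2N/v+O(N^{1/3}\log N)$. If $\epsilon<1-\FG(0)$, then $t_N(\epsilon)=2N/v+N^{1/3+o(1)}$.
\end{cor}

\section{Final remarks and open problems}\label{final}

\begin{enumerate}
\item
We have found the profile on the Grassmannians, but not on $SU_q(N)$ itself. The factor $\log N$ in Theorem \ref{main} comes from treating the $N-1$ Grassmannians one at a time. By analogy with Zhang's theorem \cite{Zh}, we expect that it can be removed, and that the profile is given by the GOE Tracy--Widom distribution. The missing ingredient is the joint law of the commuting operators $\beta_1,\dots,\beta_{N-1}$ under $\mu_t$.

\item
Without rotation invariance, the proof of Lemma \ref{intertwine} leaves terms $\xi_J^*\xi_{J'}$ with $J\ne J'$, and the $x_I$ no longer evolve by a classical Markov chain. Is there still cutoff? This question includes general KMS-symmetric functionals.

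\item
One can place a generating functional on each simple root subgroup of any $q$-deformed compact Lie group. It would be interesting to find the mixing times for the series $B$, $C$, and $D$, where the last node of the Dynkin diagram should act as a boundary.

\item
Our constants degenerate as $q\to1$. By Remark \ref{kac}, the gap of the Kac walk returns to its classical order when $1-q$ is of order $1/N$. The mixing behaviour when $q$ depends on $N$ is open.
\end{enumerate}

\end{document}
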